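\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\bfA}{\boldsymbol{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Vlod}{V_{h,\ell}^{\mathrm{LOD}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\allowdisplaybreaks

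\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large Separation and soft modes of vortex lattices\\ in the Ginzburg--Landau equation}\\[2em]
\begin{minipage}{0.85\textwidth}
{\small\textbf{Abstract.} We study global minimizers of the planar Ginzburg--Landau energy when the number of vortices grows with the material parameter $\kappa$. We prove that, away from the corners of the domain, every vortex is a simple zero and any two vortices are separated by a fixed fraction of the magnetic length. In a uniformly positive field, these vortices all have degree $+1$, they leave no holes in the bulk, and their number there equals the flux up to a perimeter term. This holds up to a fixed fraction of the second critical field, and we extend it to the model with a self-consistent field. We then apply the result to numerical analysis. For smooth nonzero fields, the inverse coercivity constant $\rho(\kappa)$ in the known error estimates grows at least like $\kappa^3$, whereas the best previous bound was $\kappa^2$. A separate example with a bounded potential shows that it need not grow polynomially. Nevertheless, minimizers in LOD multiscale spaces display a vortex pattern with the correct cores, spacing and density once $h\lesssim\kappa^{-4/3}$, regardless of the size of $\rho(\kappa)$.}
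\end{minipage}
\end{center}

\section{Introduction}
A sufficiently strong magnetic field enters a type-II superconductor along thin tubes, the vortices, which repel each other and fill the sample in a pattern named after Abrikosov \cite{Abr57}. For a cross section $\Omega\subset\R^2$, a material parameter $\kappa$ and a magnetic potential $\bfA$ with field $B=\curl\bfA$, the ground state is an order parameter $u:\Omega\to\C$ that minimizes
\begin{equation}\label{energy}
E(v)=\frac12\int_\Omega\left|\tfrac{\ci}{\kappa}\nabla v+\bfA v\right|^2+\tfrac12(1-|v|^2)^2\,\mathrm{d}x .
\end{equation}
The vortices are the zeros of $u$. For $B>0$ and large $\kappa$ one expects about $\frac{\kappa}{2\pi}\int_\Omega B$ of them, each with degree $+1$ and a core of size $\kappa^{-1}$, at mutual distances comparable to the magnetic length $(\kappa B)^{-1/2}$.

The finite element approximation of such states goes back to Du, Gunzburger and Peterson \cite{DGP92}, and D\"orich and Henning \cite{DoH24} made the error estimates explicit in $\kappa$. Blum, D\"oding and Henning \cite{BDH}, whose work is our starting point, analyzed why spaces obtained by localized orthogonal decomposition (LOD) capture vortices on coarse meshes. Refined estimates are given in \cite{CFH,DH25}. These estimates for the order parameter depend on the inverse $\rho(\kappa)$ of the coercivity constant of $E''(u)$. The computations in \cite{BDH} suggest $\rho(\kappa)\sim\kappa^{3.7}$, and algebraic growth was conjectured and tested further in \cite{Dod26}. Recently, Henning \cite{Hen26} proved $\rho(\kappa)\gtrsim\kappa^2$ for local minimizers. He showed that this rate is attained by certain states without vortices, and that $\rho$ blows up along branches of local minimizers that lose stability. These results do not tell how the vortices of a global minimizer affect $\rho(\kappa)$.

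One obstacle is that the expected picture of the vortices has, to our knowledge, not been proved. It is classical when their number stays bounded \cite{BBH,SS07}. For larger fields, Sandier and Serfaty determined the limiting vortex density \cite{SS07} and showed that blow-ups around \emph{typical} points minimize a renormalized energy of point charges \cite{SS12}. Such averaged statements leave room for a small proportion of multiple vortices, close pairs, antivortices or large holes. Contreras and Jerrard \cite{CJ22} constructed local minimizers with a prescribed large number of vortices in a restricted range of fields. Separation and equidistribution at every location are known for minimizers of the limiting point charge problem, see Rota Nodari and Serfaty \cite{RNS15}.

In this paper we establish this picture for the Ginzburg--Landau energy itself and use it to study $\rho(\kappa)$ and the numerical capture of vortices.
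\begin{itemize}
\item \emph{Geometry.} The zeros of a global minimizer are simple and separated on the scale of the magnetic length. In a uniformly positive field they have degree $+1$ and fill the bulk without holes (Theorems \ref{thm:main} and \ref{thm:boundary}). Only small neighborhoods of the corners are left out, and nothing is left out on a rectangle. Corollary \ref{cor:full} treats the model with unknown $\bfA$, for applied fields from the order of the first critical field to a fixed fraction of the second.
\item \emph{Stability.} If $B$ is $C^2$ and nonzero on some disc, then the $n$-th eigenvalue of $E''(u)$ is $\mathcal{O}(n^2\kappa^{-3})$ for $n\lesssim\kappa$. Hence $\rho(\kappa)\gtrsim\kappa^3$ for every global minimizer (Theorem \ref{thm:cubic}). For one fixed bounded potential we even find $\rho(\kappa)\ge\exp(\kappa/(3\log\kappa))$ for all large $\kappa$ (Theorem \ref{thm:exp}).
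\item \emph{Approximation.} The geometry of the density $|v|^2$ persists for all $v$ whose energy is within a small multiple of $\kappa^{-2}$ of the minimum. In LOD spaces this is achieved for $h\lesssim\kappa^{-4/3}$, without any nondegeneracy assumption (Theorem \ref{thm:almost} and Corollary \ref{cor:lod}).
\end{itemize}
We work in two dimensions throughout. We do not prove that the vortices are arranged periodically, and we do not prove an upper bound for $\rho(\kappa)$ for smooth potentials.

The key tool is the inequality $|\psi(x)-\psi(y)|\le\log(1+\kappa|x-y|)+C$ for the stream function $\psi$ of the supercurrent. It follows from inserting a vortex and an antivortex at two arbitrary points. A single vortex already exhausts the factor $1$ in front of the logarithm, so there is no room for a second one nearby. The model for this argument is Lieb's proof of separation for point charges, reproduced in \cite{RNS15}, in which one charge is moved at a time. We combine it with the product splitting of Lassoued and Mironescu \cite{LM99} and the classification of entire minimizers \cite{Mir96,San98,Sha94}. The small eigenvalues are produced by shear deformations of the vortex pattern, known in physics as Tkachenko modes \cite{Tka66}.\\[0.3em]
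{\it Outline.} Section \ref{sec:setting} fixes the setting and Section \ref{sec:stream} analyzes the stream function. The geometry of the vortices is derived in Section \ref{sec:geometry}. Section \ref{sec:rho} deals with $\rho(\kappa)$ and Section \ref{sec:lod} with discrete minimizers. An elliptic estimate is deferred to the appendix.

\section{Analytical setting}\label{sec:setting}

\subsection{Assumptions and notation}
We adopt the hypotheses of \cite{BDH} in the planar case:
\begin{enumerate}[label={(A\arabic*)}]
\item\label{A1} $\Omega\subset\R^2$ is a bounded convex polygon;
\item\label{A2} $\bfA\in L^\infty(\Omega;\R^2)$ satisfies $\div\bfA=0$ in $\Omega$ and $\bfA\cdot\mathbf{n}=0$ on $\partial\Omega$;
\item\label{A3} $\kappa\ge1$.
\end{enumerate}
A \emph{minimizer} is always a global minimizer of $E$ on $H^1(\Omega)=H^1(\Omega;\C)$. Minimizers exist and satisfy $|u|\le1$, cf.\ \cite{DGP92}. A zero is called \emph{simple} if the Jacobian determinant does not vanish there. Its degree is the sign of this determinant.

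We write $x^\perp=(-x_2,x_1)$, $x\times y=x^\perp\cdot y$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\log_+=\max\{0,\log\}$. Open discs are denoted by $D_r(x)$, and for an open set $\omega$ we put
\[
\omega[t]:=\{x\,|\,D_t(x)\subset\omega\}.
\]
A set is \emph{$s$-separated} if its points have mutual distances at least $s$. The letters $c,C$ and the symbol $\mathcal O$ refer to absolute constants, unless a dependence is indicated as in $C_\gamma$. Constants hidden in $\lesssim$ may depend on $\Omega$, $\bfA$ and the mesh regularity, but not on $\kappa$.

\subsection{The second derivative and the constant $\rho(\kappa)$}
At a minimizer $u$, the quadratic form
\[
\langle E''(u)v,v\rangle=\int_\Omega\left|\tfrac{\ci}{\kappa}\nabla v+\bfA v\right|^2+(|u|^2-1)|v|^2+2\,(\Re\bar uv)^2
\]
is nonnegative and vanishes at $v=\ci u$. Let $\lambda_1\le\lambda_2\le\dots$ be its eigenvalues with respect to the real inner product $\Re\int_\Omega v\bar w$. We define $\rho(\kappa)\in(0,\infty]$ as the smallest constant with
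\[
\langle E''(u)v,v\rangle\ge\rho(\kappa)^{-1}\|v\|_{H^1_\kappa}^2\quad\text{for all }v\perp\ci u,\qquad \|v\|_{H^1_\kappa}^2:=\|v\|_{L^2}^2+\kappa^{-2}\|\nabla v\|_{L^2}^2 .
\]
The nondegeneracy assumption (A4) of \cite{BDH} means $\rho(\kappa)<\infty$. We never use it. Every two-dimensional space contains a nonzero function orthogonal to $\ci u$. Together with the min-max principle this gives
\begin{equation}\label{minmax}
\rho(\kappa)\ge\lambda_2^{-1}\qquad\text{and}\qquad\lambda_n\le\max_{k\le n}\frac{\langle E''(u)v_k,v_k\rangle}{\|v_k\|_{L^2}^2}
\end{equation}
for any nonzero $v_1,\dots,v_n\in H^1(\Omega)$ whose supports overlap only in null sets.

\subsection{Rescaling to the core size}\label{sec:rescale}
Put $U(x)=u(x/\kappa)$, $a(x)=\bfA(x/\kappa)$ and $\nabla_a=\nabla-\ci a$. Then $\curl a=\kappa^{-1}B(\cdot/\kappa)$ and $\kappa^2E(u)=G(U;\kappa\Omega)$, where
\[
G(U;\omega):=\int_\omega\tfrac12|\nabla_aU|^2+\tfrac14(1-|U|^2)^2 .
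\]
Our arguments are local. In view of Section \ref{sec:lod}, we allow a small defect $\eta$ in the minimality.

\begin{definition}[Admissible pair]\label{def:adm}
Let $\omega\subset\R^2$ be open, $L\ge10$ and $0\le\eta\le1$. A pair $(U,a)\in H^1_{\rm loc}(\omega)\times L^\infty_{\rm loc}(\omega;\R^2)$ is \emph{$(L,\eta)$-admissible} in $\omega$ if
\begin{enumerate}[label=(\alph*)]
\item $\div a=0$, and $b:=\curl a$ satisfies $|b|\le L^{-2}$;
\item $|U|\le1$ and $-\nabla_a^2U=(1-|U|^2+p)U$ for a real function $p$ with $\|p\|_{L^\infty}\le\eta$ and $\|p\|_{L^2}\le1$;
\item $G(U;\mathcal K)\le G(V;\mathcal K)+\eta$ whenever $V\in H^1_{\rm loc}(\omega)$ equals $U$ outside a compact set $\mathcal K\subset\omega$.
\end{enumerate}
\end{definition}

On a disc $D_t(x)\subset\omega$ with $t\le L$ we can write $a=a'+\nabla\varphi$, where $a'$ is $\nabla^\perp$ of the Newtonian potential of $b\,1_{D_t(x)}$ and $\varphi$ is harmonic. Then $|a'|\le L^{-1}$, and $U'=e^{-\ci\varphi}U$ solves
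\[
-\Delta U'+2\ci a'\cdot\nabla U'+|a'|^2U'=(1-|U'|^2+p)U' .
\]
We call this the \emph{local gauge}. Interior $W^{2,s}$-estimates bound $U'$ locally in $C^{1,1/2}$. In particular, $U\in C^1(\omega)$ and $|\nabla_aU|\le C$ on $\omega[1]$.

Since $p$ is real, the current $j:=\Im(\bar U\nabla_aU)$ is divergence free. On every disc in $\omega$ it has a stream function $\psi$, unique up to a constant, with
\begin{equation}\label{psi}
j=-\nabla^\perp\psi,\qquad\text{and}\qquad|\nabla\psi|\le C\ \text{ on }\omega[1].
\end{equation}
Values of $\psi$ are only compared within such discs. Finally, we set
\[
Z:=\{x\in\omega\,|\,U(x)=0\},\quad d(x):=\min\{L,\dist(x,Z)\},\quad q:=\frac{j}{|U|^2},\quad g:=q-j .
\]

\section{The stream function of the supercurrent}\label{sec:stream}
Throughout this section, $(U,a)$ is $(L,\eta)$-admissible in $\omega$.

\subsection{Vortex cores}
The following classification is due to Mironescu \cite{Mir96} and builds on work of Sandier \cite{San98} and Shafrir \cite{Sha94}. For the properties of the profile see \cite{HH94}.

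\begin{theorem}\label{thm:mir}
There is an increasing function $F$ with $F(0)=0$, $F'(0)>0$ and $F(\infty)=1$ such that the following holds. Let $V:\R^2\to\C$ solve $-\Delta V=(1-|V|^2)V$ and minimize $G$, with $a=0$, under all compactly supported perturbations. Then $V$ is a constant of modulus one, or $V(re^{\ci\theta})=F(r)e^{\pm\ci\theta}$ up to a translation and a constant phase.
\end{theorem}

\begin{lemma}\label{lem:core}
Let $\tau>0$ and $R\ge1$. If $L^{-1}$ and $\eta$ are small enough in terms of $\tau$ and $R$, then
\[
\bigl||U(x)|-F(\dist(x,Z))\bigr|\le\tau\qquad\text{for all }x\in\omega[L].
\]
Moreover, each $z\in Z\cap\omega[L]$ is simple, it is the only zero in $D_R(z)$, and $|U(y)|\ge c|y-z|$ on $D_1(z)$.
\end{lemma}
\begin{proof}
Otherwise there are admissible pairs $(U_k,a_k)$ with $L_k\to\infty$ and $\eta_k\to0$ that violate a claim at the origin. In the local gauge on $D_{L_k}(0)$ we have $a_k\to0$ uniformly, and a subsequence of $U_k$ converges in $C^1_{\rm loc}(\R^2)$. Using $U_k+\varphi$ in Definition \ref{def:adm}(c) shows that Theorem \ref{thm:mir} applies to the limit.

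If the limit is constant, then $|U_k(0)|\to1$ and $\dist(0,Z_k)\to\infty$. Otherwise it has a single zero $z$, which is simple. By $C^1$-convergence, on any fixed disc containing $z$ the function $U_k$ eventually has exactly one zero, and this zero is simple and tends to $z$. In both cases the first claim holds for large $k$. If $U_k(0)=0$ along a subsequence, then $z=0$, and the other claims hold for large $k$ with $c=\frac12\inf_{0<t\le1}F(t)/t$. This is a contradiction.
\end{proof}

From now on we assume $L\ge L_0$ and $\eta\le\eta_0$, with absolute constants that are adjusted finitely many times. We write $n_z=\pm1$ for the degree of a zero $z\in\omega[L]$. On $\omega[2L]$, Lemma \ref{lem:core} gives $|U|\ge c\min\{1,d\}$ and hence
\begin{equation}\label{qcore}
|q|\le C/\min\{1,d\}.
\end{equation}
Since $q=\Im(\nabla U/U)-a$, we have in the interior of $\omega[2L]$, in the sense of distributions,
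\begin{equation}\label{london}
\curl q=2\pi\sum_{z\in Z}n_z\delta_z-b\qquad\text{and}\qquad\Delta\psi=b-2\pi\sum_{z\in Z}n_z\delta_z+\curl g .
\end{equation}
Compactness only separates the zeros by a large multiple of the core size. Our task is to pass from this scale to the scale $L$.

\subsection{A two-point inequality}
\begin{lemma}\label{lem:two}
If $x\in\omega[2|x-y|+L]$, then
\begin{equation}\label{two}
|\psi(x)-\psi(y)|\le\log(1+|x-y|)+C .
\end{equation}
\end{lemma}
\begin{proof}
Let $w$ be Lipschitz and equal to $1$ outside a compact set $\mathcal K\subset\omega$, and put $j_w=\Im(\bar w\nabla w)$. Then
\[
|\nabla_a(Uw)|^2=|w|^2|\nabla_aU|^2+|U|^2|\nabla w|^2+\tfrac12\nabla|U|^2\cdot\nabla|w|^2+2j\cdot j_w .
\]
Testing the equation for $U$ with $(|w|^2-1)U$, we obtain
\begin{equation}\label{split}
G(Uw;\mathcal K)-G(U;\mathcal K)=\int\tfrac12|U|^2|\nabla w|^2+j\cdot j_w+\tfrac14|U|^4(1-|w|^2)^2-\tfrac12p|U|^2(1-|w|^2).
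\end{equation}
By \eqref{psi} we may assume $r=|x-y|\ge4$. Identify $\R^2$ with $\C$. Fix once and for all a smooth map $W:\C\setminus\{0,1\}\to\mathbb S^1$ that equals $\bar\xi/|\xi|$ on $D_{1/4}(0)$, equals $(\xi-1)/|\xi-1|$ on $D_{1/4}(1)$, and equals $1$ outside $D_2(0)$. Such a map exists because the two degrees add up to zero. We choose
\[
w(\xi)=\min\{1,|\xi-x|,|\xi-y|\}\;W\Bigl(\frac{\xi-x}{y-x}\Bigr).
\]
Then $\frac12\int|\nabla w|^2\le2\pi\log r+C$, and the last two terms in \eqref{split} contribute $\mathcal O(1)$. The field $j_w$ is Lipschitz with compact support, and $\curl j_w=2\cdot1_{D_1(y)}-2\cdot1_{D_1(x)}$. With \eqref{psi} we get
\[
\int j\cdot j_w=\int\psi\curl j_w=2\pi(\psi(y)-\psi(x))+\mathcal O(1).
\]
The left side of \eqref{split} is at least $-\eta$, and $|U|\le1$. Therefore $\psi(x)-\psi(y)\le\log r+C$. Using $\bar w$ instead of $w$ gives the opposite sign.
\end{proof}
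For the radial vortex one has $|\psi(0)-\psi(y)|=\log|y|+\mathcal O(1)$ as $|y|\to\infty$. Hence the factor $1$ in \eqref{two} is optimal.

\subsection{Representation by point vortices}
We next control the error field $g$ in \eqref{london}. Extend $p$ by zero and let $P:=(1-\Delta)^{-1}|p|$ on $\R^2$, so that $P\ge0$ and $\|P\|_{L^2}\le1$. The following estimates are proved in the appendix.

\begin{lemma}\label{lem:far}
Let $x\in\omega[3L]\setminus Z$, $d=d(x)$ and $M(x):=1+\osc_{D_{d/2}(x)}\psi$. Then
\begin{align}
\fint_{D_{d/4}(x)}|q|&\le C\,M(x)\,d^{-1},\label{far1}\\
|g(x)|&\le C\,d^{-1}(1+d)^{-5/4}+C\,P(x)\,(1+d)^{-3/4}.\label{far2}
\end{align}
If $p=0$, then also
\begin{equation}\label{far3}
|\nabla_aU(x)|^2+1-|U(x)|^2\le C\,M(x)^2(1+d)^{-2}.
\end{equation}
\end{lemma}

It is essential that the constant in the next lemma does not depend on $K$.

\begin{lemma}\label{lem:rep}
Let $K\ge2$, $K^3\le s\le L$ and $x_0\in\omega[5KL]$. Assume that $Z':=Z\cap D_{2Ks}(x_0)$ is $s$-separated. Then there is a $C^1$-function $\Phi$ on $D_{Ks+1}(x_0)$ with $\Delta\Phi(x)=\fint_{D_1(x)}b$ and
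\[
\Bigl|\psi(x)+\sum_{z\in Z'}n_z\log_+|x-z|-\Phi(x)\Bigr|\le C\qquad\text{for }|x-x_0|\le Ks .
\]
\end{lemma}
\begin{proof}
Let $D=D_{Ks+2}(x_0)$, $\mu=\pi^{-1}1_{D_1(0)}$ and $\Gamma=\mu*\log|\cdot|$. The function $\Gamma$ equals $\log_+|\cdot|$ outside the unit disc and differs from it by at most $\frac12$ inside. Define
\[
\mathcal R:=\tfrac1{2\pi}\,\Gamma*\curl(1_Dg),\qquad\Phi:=\mu*\psi+\sum_{z\in Z'}n_z\Gamma(\cdot-z)-\mathcal R .
\]
By \eqref{london}, $\Delta\Phi=\mu*b$ on $D_{Ks+1}(x_0)$. By \eqref{psi}, $|\mu*\psi-\psi|\le C$. It remains to bound
\[
|\mathcal R(x)|\le C\int_D\frac{|g(y)|}{1+|x-y|}\,\mathrm dy .
\]
Consider any disc $D_t$ of radius $t\in[1,s]$. A point $y\in D_t\cap D$ either has $d(y)\ge t$, or $d(y)=|y-z|<t$ for one of boundedly many $z\in Z'$. Consequently,
\[
\int_{D_t\cap D}d^{-1}(1+d)^{-5/4}\le C\qquad\text{and}\qquad\int_{D_t\cap D}(1+d)^{-3/2}\le Ct^{1/2}.
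\]
Now \eqref{far2} and the Cauchy--Schwarz inequality give $\int_{D_t\cap D}|g|\le Ct^{1/4}$. We split $D_s(x)$ dyadically and cover the rest of $D$ by $CK^2$ discs of radius $s$. This yields $|\mathcal R(x)|\le C\sum_{k\ge0}2^{-3k/4}+CK^2s^{-3/4}\le C$.
\end{proof}

Averaging over the circle of radius $t=Ks$, we obtain under the same assumptions a formula of Jensen type:
\begin{equation}\label{jensen}
\fint_{\partial D_t(x_0)}\psi-\psi(x_0)=\frac{t^2}{4}\,\bar b-\sum_{z\in Z'}n_z\,m(z)+\mathcal O(1).
\end{equation}
Here $\bar b$ lies between the infimum and the supremum of $b$ on $D_{t+1}(x_0)$, and
\[
m(z):=\fint_{\partial D_t(x_0)}\log_+|\cdot-z|-\log_+|x_0-z| .
\]
By subharmonicity $m(z)\ge0$, and $m(z)=0$ if $|z-x_0|\ge t+1$.

When $x_0$ is itself a zero, the two-point inequality bounds $\Phi$ from one side. Harnack's inequality then bounds it from both sides.

\begin{lemma}\label{lem:rigid}
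There is an absolute constant $C_1\ge4$ with the following property. Let $K\ge2$, $\exp(C_1K^2)\le s\le L$ and $z_0\in Z\cap\omega[20KL]$, and assume that $Z\cap D_{8Ks}(z_0)$ is $s$-separated. Then all zeros in $D_{2Ks}(z_0)$ have degree $n_{z_0}$, and
\begin{equation}\label{rigid}
\bigl|\psi(x)-\psi(z_0)+n_{z_0}\log_+\dist(x,Z)\bigr|\le CK^2\qquad\text{for }x\in D_{Ks}(z_0).
\end{equation}
\end{lemma}
\begin{proof}
Passing to $(\bar U,-a)$ if necessary, we assume $n_{z_0}=1$. Apply Lemma \ref{lem:rep} with $4K$ in place of $K$, so that $Z'=Z\cap D_{8Ks}(z_0)$. Let
\[
k(t):=\log_+\frac{s/4}{\max\{1,t\}},\qquad\Lambda(x):=\sum_{z\in Z'}n_z\,k(|x-z|).
\]
The terms of $\Lambda$ vanish outside the disjoint discs $D_{s/4}(z)$. For $x\in D_{4Ks}(z_0)$ and $z\in Z'$ we have
\[
-\log_+|x-z|=k(|x-z|)+\log\frac{12Ks}{\max\{|x-z|,s/4\}}-\log(12Ks).
\]
The middle terms are nonnegative, and their sum over $z$ is $\int_{s/4}^{12Ks}\#(Z'\cap D_t(x))\frac{\mathrm dt}{t}\le CK^2$. Since $|\Delta\Phi|\le s^{-2}$, the function $\Phi$ differs from a harmonic one by at most $4K^2$. Hence there is a harmonic function $\Phi_0$ with
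\[
\psi=\Lambda+\Phi_0+\mathcal O(K^2)\qquad\text{on }D_{4Ks}(z_0).
\]
In particular $\psi(z_0)=\log s+\Phi_0(z_0)+\mathcal O(K^2)$. Lemma \ref{lem:two} gives $\psi\ge\psi(z_0)-\log s-CK^2$. The two logarithms cancel, and we arrive at
\begin{equation}\label{onesided}
\Lambda+\Phi_0\ge\Phi_0(z_0)-CK^2\qquad\text{on }D_{4Ks}(z_0).
\end{equation}
Thus $\Phi_0\ge\Phi_0(z_0)-CK^2$ outside the discs $D_{s/4}(z)$. By the minimum principle on these discs, the bound holds on all of $D_{3Ks}(z_0)$. Harnack's inequality yields $|\Phi_0-\Phi_0(z_0)|\le CK^2$ on $D_{2Ks}(z_0)$.

Returning to \eqref{onesided}, we find $\Lambda\ge-CK^2$ on $D_{2Ks}(z_0)$. At a zero of degree $-1$ we would have $\Lambda=-\log(s/4)$, which is impossible if $C_1$ is large. Therefore $\Lambda=k(\dist(\cdot,Z))=\log s-\log_+\dist(\cdot,Z)+\mathcal O(K^2)$ on $D_{Ks}(z_0)$, and \eqref{rigid} follows.
\end{proof}

\section{Geometry of the vortex set}\label{sec:geometry}
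We first continue with an admissible pair and abbreviate $L^*:=L\sqrt{\log L}$.

\subsection{Separation}
\begin{proposition}\label{prop:sep}
There are absolute constants $c_0,c_1,C_0,L_0,\eta_0>0$ such that the following holds for $L\ge L_0$ and $\eta\le\eta_0$.
\begin{enumerate}[label=(\roman*)]
\item Every zero in $\omega[C_0L]$ is simple and has distance at least $c_0L$ from all other zeros.
\item If $z\in Z\cap\omega[C_0L^*]$, then all zeros in $D_{c_1L^*}(z)$ have the same degree.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $K\ge4$ be an absolute constant that we fix below, and put $c_0=1/(8K)$ and $C_0=21K$. Suppose that a zero $z\in\omega[C_0L]$ has distance $t<c_0L$ from another zero.

If $D_{4Kt}(z)$ contains two zeros at distance less than $t/2$, we pass to this new pair and repeat. The centers move by less than $8Kc_0L=L$ in total, so the procedure stops by Lemma \ref{lem:core}. We obtain zeros $z_0\in\omega[20KL]$ and $z_1$ with $|z_0-z_1|=2s<c_0L$ such that $Z\cap D_{8Ks}(z_0)$ is $s$-separated. If $L_0$ and $\eta_0$ are chosen in terms of $K$, Lemma \ref{lem:core} also ensures $s\ge\exp(C_1K^2)$.

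By Lemma \ref{lem:rigid}, the zeros in $D_{2Ks}(z_0)$ have a common degree, say $+1$. We use \eqref{jensen} on the circle of radius $Ks\le L$ around $z_0$. Since $m(z_0)=\log(Ks)$ and $m(z_1)\ge\log(Ks)-\log(2s)$, we get
\[
\psi(z_0)-\fint_{\partial D_{Ks}(z_0)}\psi\ \ge\ \log(Ks)+\log(K/2)-C .
\]
By Lemma \ref{lem:two}, the left side is at most $\log(Ks)+C$. Neither constant depends on $K$, so we reach a contradiction once $K$ is fixed large enough.

(ii) By (i) we can apply Lemma \ref{lem:rigid} with $s=c_0L$ and with $(\log s/C_1)^{1/2}$ in the role of $K$.
\end{proof}

\subsection{Absence of holes}
\begin{proposition}\label{prop:fill}
Let $0<\gamma\le1$ and suppose in addition that $b\ge\gamma L^{-2}$ in $\omega$. Put $R=8\gamma^{-1/2}L^*$. If $\eta\le\eta_0$ and $L$ is large in terms of $\gamma$, then the following holds.
\begin{enumerate}[label=(\roman*)]
\item On $\omega[3R]$ we have $\dist(\cdot,Z)\le C_\gamma L$, and all zeros in this set have degree $+1$.
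\item For every bounded convex set $S\subset\omega[4R]$,
\[
\Bigl|\#(Z\cap S)-\frac1{2\pi}\int_Sb\Bigr|\le C_\gamma\Bigl(1+\frac{\diam S}{L}\Bigr).
\]
\item If $p=0$, then $|\nabla_aU|^2+1-|U|^2\le C_\gamma(1+\dist(\cdot,Z))^{-2}$ on $\omega[3R]$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use Lemmas \ref{lem:rep} and \ref{lem:rigid} with $s=c_0L$, with centers in $\omega[R]$, and with values of $K$ that depend only on $\gamma$. For large $L$ their assumptions hold by Proposition \ref{prop:sep}. Let $Z^+$ be the set of zeros of degree $+1$ in $\omega[L]$.

(i) Let $x_0\in\omega[3R]$. We claim that $\dist(x_0,Z^+)\le C_\gamma L$, and we may assume $\dist(x_0,Z^+)\ge L$. Let $x_1$ be a maximum point of
\[
\Psi(x):=\psi(x)-\frac{\gamma}{8}\,\frac{|x-x_0|^2}{L^2}\qquad\text{on}\qquad\Sigma:=\{x\,|\,|x-x_0|\le R,\ \dist(x,Z^+)\ge L\}.
\]
Since $x_0\in\Sigma$,
\begin{equation}\label{maxpoint}
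\frac{\gamma}{8}\,\frac{|x_1-x_0|^2}{L^2}\le\psi(x_1)-\psi(x_0).
\end{equation}
By Lemma \ref{lem:two} the right side is at most $2\log L$, so $|x_1-x_0|\le R/2$.

Choose $K_1\ge2$ such that $\gamma K_1^2/8$ exceeds the absolute constant in \eqref{jensen}, and put $t=K_1L$. Suppose that $D_{t+L}(x_1)$ does not meet $Z^+$. Then $\partial D_t(x_1)\subset\Sigma$, and \eqref{jensen} gives
\begin{equation}\label{submean}
\fint_{\partial D_t(x_1)}\Psi-\Psi(x_1)\ge\frac{\gamma K_1^2}{4}-\frac{\gamma K_1^2}{8}-C>0,
\end{equation}
which contradicts the choice of $x_1$. Hence there is $z\in Z^+$ with $|z-x_1|<t+L$. By Lemma \ref{lem:rigid}, all zeros in $D_{t+2L}(z)$ belong to $Z^+$. Thus $\dist(x_1,Z)\ge L$, and \eqref{rigid} shows
\begin{equation}\label{nearplus}
\psi(x_1)\le\psi(z)-\log L+C_\gamma .
\end{equation}
We insert this into \eqref{maxpoint} and bound $\psi(z)-\psi(x_0)$ by Lemma \ref{lem:two}. For $\xi=|x_1-x_0|/L$ we obtain $\frac\gamma8\xi^2\le\log(\xi+K_1+2)+C_\gamma$. Therefore $\xi\le C_\gamma$ and $|z-x_0|\le C_\gamma L$, which is the claim.

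In particular, each zero in $\omega[3R]$ lies within distance $C_\gamma L$ of $Z^+$. It has degree $+1$ by Lemma \ref{lem:rigid}.

(iii) Let $x\in\omega[3R]\setminus Z$. By (i), we can apply \eqref{rigid} on a disc that contains $D_L(x)$. On $D_{d(x)/2}(x)$, the function $\dist(\cdot,Z)$ varies at most by a factor $3$. Hence $M(x)\le C_\gamma$. Since $\dist(x,Z)\le C_\gamma d(x)$, the assertion follows from \eqref{far3}.

(ii) The function $d$ is $1$-Lipschitz. Therefore Fubini's theorem, \eqref{far1}, the bound $M\le C_\gamma$ and the separation give, for every disc $D_{2L}(y)\subset\omega[3R]$,
\[
\int_{D_L(y)}|q|\le C\int_{D_{2L}(y)}\Bigl(\fint_{D_{d(x)/4}(x)}|q|\Bigr)\mathrm dx\le C_\gamma\int_{D_{2L}(y)}d^{-1}\le C_\gamma L .
\]
The $L$-neighborhood of $\partial S$ is covered by $N\le C(1+\diam S/L)$ such discs $D_L(y)$. Testing the first identity in \eqref{london} with $\zeta=\max\{0,1-\dist(\cdot,S)/L\}$ gives
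\[
\Bigl|2\pi\sum_{z\in Z}\zeta(z)-\int b\zeta\Bigr|\le\int|q||\nabla\zeta|\le C_\gamma N .
\]
Replacing $\zeta$ by $1_S$ changes the left side by at most $CN$.
\end{proof}

\subsection{Vortices of Ginzburg--Landau minimizers}
We return to the original variables. Given a bound $\bar B>0$ for the field, which may depend on $\kappa$, we set
\[
r_\kappa:=(\kappa\bar B)^{-1/2}\qquad\text{and}\qquad r_\kappa^*:=r_\kappa\sqrt{\log(\kappa/\bar B)} .
\]

\begin{theorem}\label{thm:main}
Assume \ref{A1}--\ref{A3} and let $u$ be a minimizer. Let $\cU\subset\Omega$ be an open set on which $|B|\le\bar B$, and let $Z$ be the set of zeros of $u$ in $\cU$.
\begin{enumerate}[label=(\roman*)]
\item If $\bar B\le c\kappa$, then every zero in $\cU[C_0r_\kappa]$ is simple and has distance at least $c_0r_\kappa$ from all other zeros.
\end{enumerate}
Suppose in addition that $B\ge\gamma\bar B$ on $\cU$ for some $\gamma\in(0,1]$, and that $\bar B\le c_\gamma\kappa$. Then the following holds with $\cU':=\cU[C_\gamma r_\kappa^*]$.
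\begin{enumerate}[label=(\roman*),start=2]
\item All zeros in $\cU'$ have degree $+1$, and $\dist(x,Z)\le C_\gamma r_\kappa$ for all $x\in\cU'$.
\item For every convex set $S\subset\cU'$,
\[
\Bigl|\#(Z\cap S)-\frac{\kappa}{2\pi}\int_SB\Bigr|\le C_\gamma\Bigl(1+\frac{\diam S}{r_\kappa}\Bigr).
\]
\item On $\cU'$ we have $\;|\tfrac\ci\kappa\nabla u+\bfA u|^2+1-|u|^2\le C_\gamma\,(1+\kappa\dist(\cdot,Z))^{-2}$.
\end{enumerate}
The constants do not depend on $\Omega$, $\cU$, $\bfA$, $\kappa$ or $u$.
\end{theorem}
\begin{proof}
The rescaled pair is $(L,0)$-admissible in $\kappa\cU$ with $L=(\kappa/\bar B)^{1/2}=\kappa r_\kappa$. Apply Propositions \ref{prop:sep} and \ref{prop:fill}.
\end{proof}

The next theorem describes the boundary layer. It shows in particular that the width $r_\kappa^*$ in (ii) has the optimal order.

\begin{theorem}\label{thm:boundary}
Consider Theorem \ref{thm:main} with $\cU=\Omega$, and let $z\in\overline\Omega$ be a zero of $u$.
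\begin{enumerate}[label=(\roman*)]
\item If $\bar B\le c\kappa$ and $z$ has distance at least $C_\Omega r_\kappa^*$ from the corners of $\Omega$, then $\dist(z,\partial\Omega)\ge c\,r_\kappa^*$ and Theorem \ref{thm:main}(i) applies to $z$.
\item If $B\ge\gamma\bar B$, $\bar B\le c_\gamma\kappa$ and $z$ has distance at least $C_{\Omega,\gamma}r_\kappa^*$ from the corners, then $z$ has degree $+1$.
\end{enumerate}
If $\Omega$ is a rectangle, no condition on the distance to the corners is needed.
\end{theorem}
\begin{proof}
We rescale, and reflect $U$ and the one-form $a$ across the edge nearest to $z$. Thus $U$ and the tangential component of $a$ are even, while the normal component of $a$ and the field $b$ are odd. The extension of $a$ is divergence free by \ref{A2}. Any competitor on the doubled domain restricts to a competitor on each half, so the extended pair is $(L,0)$-admissible. The corner conditions ensure that all discs used below lie in the doubled domain. For a rectangle, repeated reflection gives an admissible pair in all of $\R^2$, and we read ``edge'' as the whole boundary where appropriate.

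(i) A zero on the edge cannot be simple, since $U$ is even. Any other zero has a mirror image of the opposite degree. The claim thus follows from Proposition \ref{prop:sep}.

(ii) We use the notation from the proof of Proposition \ref{prop:fill}. Suppose that $n_z=-1$. Then $z$ lies within distance $3R$ of the edge, and we arrange that the pair is admissible in $D_{30R}(z)$. Normalize $\psi$ to be odd. Lemma \ref{lem:two}, applied to mirror points, gives for large $L$
\begin{equation}\label{odd}
|\psi|\le\tfrac23\log L\qquad\text{on }D_{2R}(z).
\end{equation}
Choose $x_0$ with $|x_0-z|=c_0L/2$. Then $\dist(x_0,Z^+)\ge L$ by Proposition \ref{prop:sep}(ii), and $\psi(x_0)\ge\frac14\log L$ by \eqref{rigid} and \eqref{odd}. Let $x_1$ maximize $\Psi$ on $\Sigma\cap\overline{\kappa\Omega}$. As before, $|x_1-x_0|\le R/2$, and $\psi(x_1)\ge\frac14\log L$ by \eqref{maxpoint}.

The disc $D_{t+L}(x_1)$ does not meet $Z^+$, since \eqref{nearplus} and \eqref{odd} would give $\psi(x_1)<0$. Suppose that it contains a point $y$ of the edge. By (i) there are no zeros in $D_{cL^*}(y)$. Lemma \ref{lem:rep} with $s=L$ gives $\psi=\Phi+\mathcal O(1)$ on $D_{cL^*/2}(y)$, where $|\Phi|\le\log L$ and $|\Delta\Phi|\le L^{-2}$. The interior gradient estimate yields $|\nabla\Phi|\le C\sqrt{\log L}/L$ on $D_{cL^*/4}(y)$. As $\psi(y)=0$, we get $\psi(x_1)\le C_\gamma\sqrt{\log L}$, which is too small.

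Hence $D_{t+L}(x_1)\subset\kappa\Omega\setminus Z^+$, and \eqref{submean} contradicts the choice of $x_1$.
\end{proof}

No smoothness of $B$ was needed so far. This allows us to treat the full model, in which $\bfA\in H^1(\Omega;\R^2)$ is unknown and a constant applied field $H$ is given:
\[
E_{\rm GL}(u,\bfA):=E(u)+\frac12\int_\Omega|\curl\bfA-H|^2 .
\]
In these units the first critical field is of order $\kappa^{-1}\log\kappa$ and the second is of order $\kappa$, cf.\ \cite{SS07}.

\begin{corollary}\label{cor:full}
Let $\Omega$ be any bounded domain that is convex or smooth, let $\kappa\ge\kappa_0(\Omega)$, and let
\[
2\kappa^{-1}\log\kappa\le H\le c\,\kappa .
\]
Let $(u,\bfA)$ minimize $E_{\rm GL}$, in the gauge $\div\bfA=0$, $\bfA\cdot\mathbf n=0$. Then all conclusions of Theorem \ref{thm:main} hold with $\cU=\{x\in\Omega\,|\,\dist(x,\partial\Omega)>5/\kappa\}$, $\bar B=\frac32H$ and $\gamma=\frac13$. If $\Omega$ is a rectangle, they hold with $\cU=\Omega$, as do those of Theorem \ref{thm:boundary}.
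\end{corollary}
\begin{proof}
The function $u$ minimizes $E$ for the given $\bfA$, and $|u|\le1$. It therefore suffices to show $|B-H|\le\kappa^{-1}\log\kappa$ on $\cU$. After rescaling, put $\psi:=\kappa(B(\cdot/\kappa)-H)$, so that $b=H/\kappa+\psi/\kappa^2$. Variation of $\bfA$ gives
\[
\int_{\kappa\Omega}j\cdot Y=\int_{\kappa\Omega}\psi\curl Y\qquad\text{for all }Y\in H^1(\kappa\Omega;\R^2).
\]
Thus $\psi\in H^1_0(\kappa\Omega)$ is a stream function of $j$, and we have to prove $|\psi|\le\log\kappa$.

Because of the natural boundary condition, \eqref{split} holds on $\kappa\Omega$ for every Lipschitz function $w$. Let $D_1(x)\subset\kappa\Omega$. Taking $w(\xi)=(\xi-x)/\max\{1,|\xi-x|\}$ and its conjugate, we obtain
\begin{equation}\label{meanpsi}
\Bigl|\fint_{D_1(x)}\psi\Bigr|\le\tfrac12\log\kappa+C_\Omega .
\end{equation}
Now let $D_5(x)\subset\kappa\Omega$. Testing the equation with $\zeta^2U$ for a cutoff $\zeta$ bounds $\nabla_aU$, and hence $\nabla\psi$, in $L^2(D_4(x))$ by an absolute constant. With \eqref{meanpsi} and the Sobolev--Poincar\'e inequality we get $\|b\|_{L^4(D_4(x))}\le C$. The potential $a'$ of the local gauge is then bounded, so $|\nabla\psi|\le C$ on $D_3(x)$. Hence \eqref{meanpsi} implies $|\psi(x)|\le\log\kappa$.

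On a rectangle, every point lies within distance $2$ of a center for which \eqref{meanpsi} holds. The last step then applies to the reflected pair at every point.
\end{proof}

\section{Growth of the constant $\rho(\kappa)$}\label{sec:rho}

\subsection{Shear modes of the vortex pattern}
A slow change of phase, $v=\ci\chi u$, has a Rayleigh quotient of order $\kappa^{-2}$ because it creates a current. In the presence of vortices, this current can be cancelled by moving them along the level lines of $\chi$.

\begin{theorem}\label{thm:cubic}
Assume \ref{A1}--\ref{A3} for a fixed potential $\bfA$, and let $B$ be of class $C^2$ and not identically zero on some disc in $\Omega$. Then there is $c_{\bfA}>0$ such that, for all sufficiently large $\kappa$ and every minimizer,
\[
\lambda_n\lesssim n^2\kappa^{-3}\quad\text{for }1\le n\le c_{\bfA}\,\kappa,\qquad\text{and in particular}\qquad\rho(\kappa)\gtrsim\kappa^3 .
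\]
\end{theorem}
\begin{proof}
We shrink the disc, and conjugate if necessary, to obtain a disc $\cU$ with $B\in C^2(\overline\cU)$ and $B>0$ on $\overline\cU$. We rescale as in Section \ref{sec:rescale}, which leaves Rayleigh quotients unchanged, and write $Q(v)=\langle G''(U)v,v\rangle$. Here $L^2=\kappa/\bar B$ with $\bar B=\max_{\overline\cU}B$. By elliptic regularity, $a$ and $U$ are of class $C^2$ in $\kappa\cU$.

Let $D_{2T}(x_0)$ be a disc with $T\ge L$ in the concentric half of $\kappa\cU$. On this disc Proposition \ref{prop:fill} applies, $b$ is comparable to $L^{-2}$, and $|\nabla^kb|\lesssim L^{-2}T^{-k}$ for $k\le2$. Put $e:=|\nabla_aU|^2+(1-|U|^2)^2$ and $r_0:=c_0L/4$. Propositions \ref{prop:sep} and \ref{prop:fill}(iii) give
\begin{equation}\label{ebound}
e\lesssim L^{-2}\ \text{ where }\dist(\cdot,Z)\ge r_0/2,\qquad\qquad\int_{D_{2T}(x_0)}|j|\lesssim T^2/L .
\end{equation}
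{\it Step 1: Inner variations.} Let a vector field $X\in C^1$ and a smooth real function $\chi$ have compact support in $D_{2T}(x_0)$. For small $t$, put $\phi_t=\mathrm{id}+tX$ and define $U_t$ by
\[
U_t\circ\phi_t=e^{\ci\theta_t}U,\qquad\theta_t:=t\chi+\int_0^t(a\circ\phi_s)\cdot X\,\mathrm ds .
\]
Then $U_t=U+tv+o(t)$ in $H^1$, where
\begin{equation}\label{mode}
v=\ci\chi U-X\cdot\nabla_aU .
\end{equation}
Since $U$ is a critical point, $G(U_t)=G(U)+\frac{t^2}2Q(v)+o(t^2)$.

On the other hand, $(\nabla\phi_t)^{\mathsf T}(\nabla_aU_t)\circ\phi_t=e^{\ci\theta_t}(\nabla_aU-\ci\alpha_tU)$ with $\alpha_t=(\nabla\phi_t)^{\mathsf T}(a\circ\phi_t)-a-\nabla\theta_t$. Differentiation in $t$ shows that the $k$-th component of $\alpha_t$ is $\int_0^t(b\circ\phi_s)\,X\times\partial_k\phi_s\,\mathrm ds$. Hence $\alpha_t=t\alpha'+\frac{t^2}2\alpha''(X)+o(t^2)$ with
\[
\alpha'=bX^\perp-\nabla\chi,\qquad\alpha''(X)=(X\cdot\nabla b)X^\perp+b\,(X\times\partial_kX)_{k=1,2}.
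\]
With $J_t=\det\nabla\phi_t$, a change of variables gives
\[
G(U_t)=\int\Bigl(\tfrac12\bigl|(\nabla\phi_t)^{-\mathsf T}(\nabla_aU-\ci\alpha_tU)\bigr|^2+\tfrac14(1-|U|^2)^2\Bigr)J_t .
\]
The $k$-th Taylor coefficients of $J_t$ and $(\nabla\phi_t)^{-\mathsf T}$ are bounded by $C|\nabla X|^k$. Moreover, $|\nabla_aU-\ci\alpha U|^2=|\nabla_aU|^2-2\alpha\cdot j+|\alpha|^2|U|^2$. Comparing the coefficients of $t$ and $t^2$ in the two expansions, we find
\begin{align}
\Bigl|\int j\cdot\alpha'\Bigr|&\le C\int|\nabla X|\,e,\label{var1}\\
Q(v)&\le C\int\bigl(|\nabla X|^2e+|\alpha'|^2\bigr)+\Bigl|\int j\cdot\alpha''(X)\Bigr| .\label{var2}
\end{align}
{\it Step 2: Rigid motion of the cores.} For each zero $z$, take a smooth cutoff $0\le\zeta_z\le1$ with support in $D_{r_0}(z)$, with $\zeta_z=1$ on $D_{r_0/2}(z)$ and $|\nabla\zeta_z|\le C/r_0$. For a field $Y\in C^1_c(D_T(x_0))$ define
\[
Y^\sharp:=Y+\sum_z\zeta_z\,(Y(z)-Y).
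\]
This field is supported in $D_{2T}(x_0)$ and constant on each $D_{r_0/2}(z)$. It satisfies $|Y^\sharp-Y|\le L\|\nabla Y\|_\infty$ and $|\nabla Y^\sharp|\le C\|\nabla Y\|_\infty$. We use \eqref{var1} with $X=Y^\sharp$ and $\chi=0$, and then both parts of \eqref{ebound}, to obtain
\begin{equation}\label{pressure}
\Bigl|\int b\,j\cdot Y^\perp\Bigr|\lesssim\frac{T^2}{L^2}\,\|\nabla Y\|_\infty .
\end{equation}
{\it Step 3: The test function.} Fix $\chi_0\in C_c^\infty(D_1(0))$ with $\chi_0=1$ on $D_{1/2}(0)$, and let $\chi=\chi_0((\cdot-x_0)/T)$. Define $X_0$ by $bX_0^\perp=\nabla\chi$, and put $X=X_0^\sharp$, $X_1=X-X_0$ and $\nu=L^2/T^2$. Then
\[
|\nabla^kX_0|\lesssim\nu T^{1-k}\quad(k\le2),\qquad|X|\lesssim\nu T,\qquad|\nabla X|\lesssim\nu,\qquad|X_1|\lesssim\nu L .
\]
Since $\alpha'=bX_1^\perp$, the first integral in \eqref{var2} is $\lesssim\nu^2L^{-2}T^2=\nu$ by \eqref{ebound}. For the second one we write
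\[
bX\times\partial_kX=bX_0\times\partial_kX_0+bX_1\times\partial_kX-\partial_k(bX_0)\times X_1+\partial_k(bX_0\times X_1),
\]
which shows
\[
\bigl|\alpha''(X)-\alpha''(X_0)-\nabla(bX_0\times X_1)\bigr|\lesssim\nu^2/L .
\]
Integrated against $j$, this remainder contributes $\lesssim\nu$ by \eqref{ebound}. The gradient contributes nothing because $\div j=0$. Finally, $\alpha''(X_0)=bY^\perp$ for a field $Y\in C^1_c(D_T(x_0))$ with $\|\nabla Y\|_\infty\lesssim\nu^2$, so it contributes $\lesssim\nu$ by \eqref{pressure}. Altogether,
\[
Q(v)\lesssim L^2/T^2 .
\]
{\it Step 4: Conclusion.} At points of $D_{T/2}(x_0)$ with $\dist(\cdot,Z)\ge r_0$, we have $\chi=1$, $|U|\ge\frac34$ and $|X\cdot\nabla_aU|\lesssim L/T$. If $T/L$ exceeds a large constant, then \eqref{mode} gives $|v|\ge\frac12$ at these points. Since the discs $D_{2r_0}(z)$ are disjoint, such points fill at least half of $D_{T/2}(x_0)$. Hence
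\[
Q(v)/\|v\|_{L^2}^2\lesssim L^2/T^4\lesssim\kappa/T^4 .
\]
We can place $n$ disjoint discs $D_{2T}(x_0)$ with $T$ comparable to $\kappa/\sqrt n$, and $T/L$ is large enough if $n\le c_{\bfA}\kappa$. Now \eqref{minmax} finishes the proof.
\end{proof}

\begin{remark}[Consequences for resolution conditions]\label{rem:res}
Theorem \ref{thm:cubic} covers every smooth nonzero field, including the test case of \cite{BDH}. There, Table 1 gives $\kappa^3\lambda_2\approx21,\,38,\,8,\,0.5,\,18$ for $\kappa=8,12,16,20,32$. Discarding a bounded number of neutral directions, as in \cite{Hen26}, does not affect the bound. The condition $h\lesssim\rho(\kappa)^{-1/4}\kappa^{-1}$ of \cite{BDH} for the mesh size of the LOD space therefore requires at least $h\lesssim\kappa^{-7/4}$. The condition $\rho(\kappa)(h\kappa)^2\lesssim1$ of \cite{DH25} requires $h\lesssim\kappa^{-5/2}$.
\end{remark}

\subsection{Failure of polynomial growth for bounded potentials}
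A rapidly oscillating potential can create a normal barrier that almost decouples the phases on its two sides. The next result shows that \ref{A1}--\ref{A3} imply no polynomial bound, even for global minimizers. Recall that $\rho(\kappa)=\infty$ if the minimizer is degenerate.

\begin{theorem}\label{thm:exp}
On $\Omega=(0,1)^2$ there is a potential with \ref{A2}, independent of $\kappa$, such that for all sufficiently large $\kappa$ every minimizer has
\[
\rho(\kappa)\ge\exp\Bigl(\frac{\kappa}{3\log\kappa}\Bigr).
\]
\end{theorem}
\begin{proof}
Let $\Sigma$ be the union of $\partial\Omega$, the line $\{x_1=\frac12\}$ and the lines $\{x_1=\frac12+1/\log k\}$ for integers $k\ge100$. Put $\xi=2\dist(\cdot,\Sigma)$ and $\bfA=\nabla^\perp\xi$. Then \ref{A2} holds and $|\bfA|=2$ almost everywhere.

For $\kappa\ge100$ let $w=1/\log\lceil\kappa\rceil$ and $S=\{x\in\Omega\,|\,0<x_1-\frac12<w\}$. On $S$ we have $\xi\le1/(2\kappa)$. Let $v\in H^1(\Omega)$ vanish outside $S$. Since $\xi=0$ on $\partial\Omega$, integration by parts gives
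\[
\frac2\kappa\Bigl|\int\bfA\cdot\Im(\bar v\nabla v)\Bigr|=\frac4\kappa\Bigl|\int\xi\det\nabla v\Bigr|\le\frac1{\kappa^2}\int|\nabla v|^2,
\]
and therefore $\|\frac\ci\kappa\nabla v+\bfA v\|_{L^2}^2\ge4\|v\|_{L^2}^2$.

We now argue as in Agmon's decay estimates \cite{Agm82}. For a real Lipschitz function $\varphi$, testing the equation for $u$ with $\varphi^2u$ gives
\begin{equation}\label{ims}
\langle E''(u)\ci\varphi u,\ci\varphi u\rangle=\int\left|\tfrac\ci\kappa\nabla(\varphi u)+\bfA\varphi u\right|^2-(1-|u|^2)\varphi^2|u|^2=\kappa^{-2}\int|\nabla\varphi|^2|u|^2 .
\end{equation}
Take $\varphi=\sinh(\kappa t)$ with $t=\dist(\cdot,\Omega\setminus S)$. Then $3\int\varphi^2|u|^2\le\int(1+\varphi^2)|u|^2$, so $\int\sinh^2(\kappa t)|u|^2\le\frac12$.

Choose two cutoff functions $\chi_\pm$ of $x_1$ with $\chi_+\chi_-=0$, each equal to $1$ on one component of $\Omega\setminus S$, whose gradients are bounded by $4/w$ and supported in $\{t\ge w/4\}$. By \eqref{ims}, the functions $v_\pm=\ci\chi_\pm u$ satisfy $\langle E''(u)v_\pm,v_\pm\rangle\le Ce^{-\kappa w/2}$.

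Each component of $\Omega\setminus S$ contains a fixed disc on which $\bfA$ is constant. Let $\zeta\neq0$ be a smooth real function supported there. Testing $E''(u)\ge0$ with $\zeta e^{\ci\kappa\bfA\cdot x}$ gives $0\le\kappa^{-2}\int|\nabla\zeta|^2+\int(3|u|^2-1)\zeta^2$. Hence $\|v_\pm\|_{L^2}\ge c$ for large $\kappa$, and \eqref{minmax} yields $\rho(\kappa)\ge c\,e^{\kappa w/2}$.
\end{proof}

\section{Vortex capturing in multiscale spaces}\label{sec:lod}
The small eigenvalues show that the order parameter can be changed at very little cost in energy. The geometry of Theorem \ref{thm:main} is more robust. To see this, we replace an approximate minimizer by the solution of a penalized problem, in the spirit of the selection principle of Cicalese and Leonardi \cite{CL12}. We penalize only the density, so that the current remains divergence free.

\begin{theorem}\label{thm:almost}
Assume \ref{A1}--\ref{A3} and $0<\gamma\bar B\le B\le\bar B$ on an open set $\cU\subset\Omega$. For every $\tau>0$ there are $\varepsilon_\tau,c_{\tau,\gamma}>0$ with the following property. If $\bar B\le c_{\tau,\gamma}\kappa$ and $v\in H^1(\Omega)$ satisfies
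\begin{equation}\label{tolerance}
E(v)\le\min E+\varepsilon_\tau\,\kappa^{-2},
\end{equation}
then there is a set $Z\subset\cU$ that obeys the separation, covering and counting estimates in Theorem \ref{thm:main}(i)--(iii), such that
\begin{equation}\label{capture}
\fint_{D_{1/\kappa}(x)}\Bigl(|v|^2-F\bigl(\kappa\dist(\cdot,Z)\bigr)^2\Bigr)^2\le\tau\qquad\text{for every }x\in\cU' .
\end{equation}
\end{theorem}
\begin{proof}
Let $\eta\le\eta_0$ be fixed later and put $\varepsilon_\tau=\eta^2/4$. We work on $\kappa\Omega$, where $V=v(\cdot/\kappa)$ satisfies $G(V)\le\min G+\eta^2/4$. The truncation $\hat V=V/\max\{1,|V|\}$ has $|\nabla_a\hat V|\le|\nabla_aV|$. Therefore
\[
G(\hat V)+\tfrac14\bigl\||V|^2-|\hat V|^2\bigr\|_{L^2}^2\le G(V),\qquad\text{so}\qquad\bigl\||V|^2-|\hat V|^2\bigr\|_{L^2}\le\eta .
\]
Let $U$ minimize $G(W)+\frac\eta4\||W|^2-|\hat V|^2\|_{L^2}^2$ over $W\in H^1(\kappa\Omega)$. It exists by the direct method, and truncation shows $|U|\le1$. Comparison with $\hat V$ gives
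\[
G(U)\le\min G+\eta^2/4\qquad\text{and}\qquad\bigl\||U|^2-|\hat V|^2\bigr\|_{L^2}^2\le\eta .
\]
The Euler--Lagrange equation is the one in Definition \ref{def:adm}(b) with $p=\eta(|\hat V|^2-|U|^2)$. Hence $(U,a)$ is $(L,\eta)$-admissible in $\kappa\cU$ with $L=\kappa r_\kappa$. Let $\kappa Z$ be the set of zeros of $U$ in $\kappa\cU$. Propositions \ref{prop:sep} and \ref{prop:fill} give the geometric estimates. Since $\||V|^2-|U|^2\|_{L^2}\le2\sqrt\eta$, Lemma \ref{lem:core} gives \eqref{capture} if $\eta$ and $L^{-1}$ are small in terms of $\tau$.
\end{proof}

The order $\kappa^{-2}$ in \eqref{tolerance} is optimal. Indeed, by \eqref{split}, cutting a minimizer off on one disc of radius $1/\kappa$ costs only $C\kappa^{-2}$, and it violates \eqref{capture} for small $\tau$.

Finally, let $\Vlod\subset H^1(\Omega)$ be the LOD space of \cite[Section 5]{BDH} with stabilization parameter $\beta=0$. It is built on a shape-regular, conforming and quasi-uniform triangulation of mesh size $h$, with correctors localized to $\ell$ layers. We only need the following estimate from \cite[Lemma 5.6]{BDH}, which does not rely on nondegeneracy. There is $\theta\in(0,1)$, independent of $\kappa$ and $h$, such that for $h\kappa$ below a constant every minimizer satisfies
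\begin{equation}\label{lodapprox}
\min_{v\in\Vlod}\|u-v\|_{H^1_\kappa}\lesssim(h\kappa)^3+\theta^\ell .
\end{equation}

\begin{corollary}\label{cor:lod}
Let $\bfA$ be a fixed potential as in Theorem \ref{thm:almost} and let $\tau>0$. There are constants $c_*,C_*>0$, independent of $\kappa$, $h$ and $\ell$, such that for
\[
\kappa\ge C_*,\qquad h\le c_*\,\kappa^{-4/3}\qquad\text{and}\qquad\ell\ge C_*\log\kappa
\]
the conclusion of Theorem \ref{thm:almost} holds for every global minimizer of $E$ in $\Vlod$.
\end{corollary}
\begin{proof}
Let $u+w$ be the best approximation in \eqref{lodapprox}. Given $\delta\in(0,1)$, suitable constants $c_*$ and $C_*$ ensure $\|w\|_{H^1_\kappa}\le\delta/\kappa$. We use $E'(u)=0$, the bound $|u|\le1$ and Ladyzhenskaya's inequality $\|w\|_{L^4}^4\lesssim\kappa^2\|w\|_{H^1_\kappa}^4$ to obtain
\[
E(u+w)-E(u)=\tfrac12\langle E''(u)w,w\rangle+\int_\Omega\Re(\bar uw)|w|^2+\tfrac14|w|^4\ \lesssim\ \delta^2\kappa^{-2}.
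\]
A discrete minimizer has energy at most $E(u+w)$. It thus satisfies \eqref{tolerance} if $\delta$ is small.
\end{proof}

The corollary does not assert that the discrete vortices occupy the same positions as those of a particular exact minimizer. It guarantees that, throughout $\cU'$, the computed density has cores of the correct shape, without clusters or holes, and in the correct number up to a perimeter term. By Remark \ref{rem:res}, this happens on meshes that are coarser, by a power of $\kappa$, than those allowed by the conditions involving $\rho(\kappa)$ in \cite{BDH,DH25}.

\appendix
\section{Proof of the estimates away from the cores}
We use the perturbative estimate of Meyers \cite{Mey63} in the following form. There is an absolute constant $\tau_0>0$ such that, if $|k-1|\le\tau_0$ and $\div(k\nabla\psi)=b$ weakly in $D_r$, then
\begin{equation}\label{meyers}
\Bigl(\fint_{D_{r/2}}|\nabla\psi|^{16}\Bigr)^{1/16}\le\frac Cr\Bigl(\osc_{D_r}\psi+r^2\|b\|_{L^\infty}\Bigr).
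\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:far}]
If $d$ is bounded by an absolute constant, all claims follow from \eqref{qcore} and $|\nabla_aU|\le C$. We may thus assume that $r:=d/2$ exceeds a large absolute constant. We write $f=|U|$, and discs without a center are centered at $x$.

By Lemma \ref{lem:core}, $f\ge\frac34$ and $f^{-2}\le1+\tau_0$ on $D_r$. By Lemma \ref{lem:two}, $M:=M(x)\le C\log r$. On $D_r$ we have $\curl q=-b$, that is,
\begin{equation}\label{psieq}
\div(f^{-2}\nabla\psi)=b,\qquad\text{or equivalently}\qquad\Delta\psi=f^2b+2f^{-1}\nabla f\cdot\nabla\psi .
\end{equation}
The equation for the modulus reads $-\Delta f+|q|^2f=(1-f^2+p)f$. Hence $\sigma:=1-f\in[0,1]$ satisfies
\begin{equation}\label{sigmaeq}
-\Delta\sigma+f(1+f)\sigma=f(|q|^2-p),\qquad\text{and so}\qquad-\Delta\sigma+\sigma\le|q|^2+|p| .
\end{equation}
Let $D_t(y)\subset D_r$, and let $I_0$ be the modified Bessel function, for which $I_0(t)\ge t^2/4$. Comparing $\sigma$ with the supersolution $\sup_{D_t(y)}|q|^2+P+I_0(|\cdot-y|)/I_0(t)$ gives
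\begin{equation}\label{compare}
\sigma(y)\le\sup_{D_t(y)}|q|^2+P(y)+4t^{-2}.
\end{equation}
{\it Proof of \eqref{far1}:} Since $r^2|b|\le1$ and $|q|\le2|\nabla\psi|$, this follows from \eqref{meyers} and \eqref{psieq}. We also obtain $\|\nabla\psi\|_{L^{16}(D_{r/2})}\le CMr^{-7/8}\le Cr^{-3/4}$.\\[0.3em]
{\it Proof of \eqref{far2}:} Let $y\in D_{r/3}$. As $|\nabla f|\le C$, the second form of \eqref{psieq} gives $\|\Delta\psi\|_{L^{16}(D_1(y))}\le Cr^{-3/4}$. The interior $W^{2,16}$-estimate on $D_1(y)$ then yields $|q(y)|\le Cr^{-3/4}$. Now \eqref{compare} with $t=r/12$ shows $\sigma\le Cr^{-3/2}+P$ on $D_{r/4}$. It remains to note that $|g|\le2\sigma|q|$.\\[0.3em]
{\it Proof of \eqref{far3}:} Let $p=0$. The previous step and \eqref{sigmaeq} give $\sigma+|\Delta\sigma|\le Cr^{-3/2}$ on $D_{r/4}$. Interior estimates on unit discs imply $|\nabla f|\le Cr^{-3/2}$ on $D_{r/5}$. The drift in \eqref{psieq} is therefore bounded by $C/r$ there, and the interior gradient estimate at scale $r$ gives $|q|\le CM/r$ on $D_{r/6}$. From \eqref{compare} with $t=r/6$ we get $\sigma(x)\le CM^2r^{-2}$. The identity $|\nabla_aU|^2=|\nabla f|^2+f^2|q|^2$ completes the proof.
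\end{proof}

\end{document}
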